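# Existence and equidistribution of special Lagrangian submanifolds in compact Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compact Calabi–Yau manifold of dimension $n\ge3$ with holonomy $\mathrm{SU}(n)$, or with rational Kähler class, contains closed immersed special Lagrangian submanifolds. For $n=3$ they can be taken embedded. Their phases are dense, and they represent multiples of all rational classes in an open cone, subject only to the classical topological obstructions. The Calabi–Yau structure is never deformed and need not be near any degeneration.

## 1. Results

Let $(X,\omega,\Omega)$ be a compact connected Calabi–Yau manifold of complex dimension $n\ge3$. Let $\mathcal G\to X$ be the bundle of oriented Lagrangian planes, regarded as unit $n$-vectors. The parallel form $\Omega$ is normalized so that $\Omega(\xi)=e^{i\theta(\xi)}$ on $\mathcal G$. A Lagrangian is *special* if its phase $\theta$ is constant [HL].

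On an immersed Lagrangian $L$ we have $TX|_L\cong TL\otimes\mathbb C$, so the odd Chern classes of $X$ restrict to torsion classes. Hence the class of any closed oriented immersed Lagrangian lies in
$$\mathcal H=\{\gamma\in H_n(X;\mathbb Q):\ \gamma\cap[\omega]=0,\ \ \gamma\cap c_j(X)=0\text{ for all odd }j\}.$$
For $n\le5$ this is the whole rational primitive homology.

**Theorem A.** *Suppose that $[\omega]$ is a real linear combination of rational $(1,1)$-classes. (This holds if the holonomy is $\mathrm{SU}(n)$ or if $[\omega]$ is rational.) There is an open cone $\mathcal C\subset\mathcal H\otimes\mathbb R$, containing the Poincaré dual of $\operatorname{Re}(e^{i\vartheta}\Omega)$ for every $\vartheta$, with the following property. Every $\gamma\in\mathcal C\cap\mathcal H$ has a positive multiple represented by a closed connected immersed special Lagrangian with only transverse double points. If $n=3$, it can be chosen embedded.*

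*Consequently, the classes of closed immersed special Lagrangians span exactly $\mathcal H$, and their phases are dense in the circle.*

For these manifolds and $n=3,4,5$, this proves the Mirror Hodge Conjecture of [IJMMP], which says that every primitive class is a rational combination of special Lagrangian cycles.

Theorem A follows from an analogue of the approximation of a Hodge form by divisors. Let $\mathcal S=\{\theta=0\}\subset\mathcal G$. A signed measure $\nu$ on $\mathcal G$ defines the current $T_\nu(\beta)=\int\beta(\xi)\,d\nu$. For a Lagrangian $L$, let $|L|$ be the push-forward of its volume measure to $\mathcal G$.

**Theorem B.** *Let $\mu$ be a measure on $\mathcal S$ with smooth positive density. Suppose that $T_\mu$ is closed and that its class $\gamma$ lies in $\mathcal H$. Then there are closed connected immersed special Lagrangians $L_j$ of phase $0$ and integers $k_j>0$ with*
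$$[L_j]=k_j\gamma,\qquad |L_j|/k_j\to\mu\quad\text{weakly}.$$
*They have only transverse double points, and are embedded if $n=3$.*

The proof does not bound $k_j$ or control the Hamiltonian isotopy class.

### Previous work

The classical compact examples are flat subtori, real loci [Br], and hyperkähler rotations of complex submanifolds. The connected sum theorems of D. Lee [Le], Y.-I. Lee [YL] and Joyce [J] glue in Lawlor necks [La]. They need special Lagrangians as input, and [Le] must also deform the Calabi–Yau structure.

Other existence theorems work near degenerations. They include the vanishing spheres of Hein–Sun [HS], Y. Li's torus fibrations [Li], and the examples of Chiu–Lin in collapsing K3 fibrations [CL]. The preprint [CW] states generation results for possibly singular special Lagrangian cycles by a flow method; we do not use it. To my knowledge, it was not known that every smooth quintic threefold contains even one closed special Lagrangian submanifold.

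### Method

Section 3 constructs closed Lagrangians with uniformly small phase. We first allow sheets of negative multiplicity and then cancel them against positive sheets. This borrows the absorption idea from combinatorics [RRS], and is related to the construction of cycles with prescribed Gauss image in [BI, DLY].

Sections 4–6 join very many perturbed copies of such a Lagrangian by Lawlor necks arranged along expander graphs. The phase behaves like a charge that can flow through the necks, as in Joyce's balancing condition [J], and we use this to remove it. As in [CLL], non-exact deformations are what make the estimates uniform. Section 7 treats self-intersections.

## 2. Preliminaries

We use two facts from linear algebra.

**(L1)** A primitive $n$-form that vanishes on a nonempty open set of Lagrangian planes is zero. This follows from analyticity and the irreducibility of the primitive forms under $\mathrm{Sp}(2n,\mathbb R)$.

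**(L2)** The planes in $\mathcal S_x$ span the primitive $n$-vectors annihilated by $\operatorname{Im}\Omega$. Indeed, the primitive $(p,n-p)$-forms with $0<p<n$ are distinct nontrivial irreducible $\mathrm{SU}(n)$-modules. Unit scalars preserve each of them, so by (L1) none vanishes on $\mathcal S_x$.

**Proof of Theorem A from Theorem B.** Write $[\omega]=\sum a_i\omega_i$, with $\omega_i$ rational $(1,1)$-classes and $a_i$ linearly independent over $\mathbb Q$. Then $\mathcal H\otimes\mathbb R$ is cut out by the $\omega_i$ and the odd $c_j$. By type, it contains the duals of $\operatorname{Re}(e^{i\vartheta}\Omega)$.

Let $\gamma\in\mathcal H\otimes\mathbb R$ have $\int_\gamma\Omega\neq0$, and rotate $\Omega$ so that $Z=\int_\gamma\Omega/\operatorname{Vol}X>0$. The harmonic representative of $\gamma$ is a primitive $n$-vector field $Z\xi_0+\xi'$. Here $\xi_0$ is the barycentre of the invariant probability measure $d\xi$ on $\mathcal S_x$, and $\Omega(\xi')=0$.

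By (L2), $\xi'=\int f(\xi)\,\xi\,d\xi$ for a smooth fibrewise linear function $f$ with $|f|\le C|\xi'|$. If $C\sup|\xi'|<Z$ and $\gamma$ is rational, Theorem B applies to $\mu=(Z+f)\,d\xi\,d\mathrm{vol}$. This inequality defines $\mathcal C$. ∎

**Smoothing.** Put $\mathcal G_\varepsilon=\{|\theta|<\varepsilon\}$, and let $\varpi(\xi)=e^{-i\theta/n}\xi$ be its projection to $\mathcal S$. A symplectomorphism $\varphi$ acts on measures by push-forward weighted with the $n$-dimensional Jacobian, so that $\varphi_\#|L|=|\varphi L|$.

Choose finitely many functions $F_i$ whose 2-jets span at every point. Let $\varphi_t$ be the time-one Hamiltonian flow of $\sum t_iF_i$. For each $\xi\in\mathcal G$, the map $t\mapsto\varphi_t\xi$ is a submersion near $0$. Fix a smooth probability density $\kappa$ supported in the unit ball, with $\kappa(0)>0$, and a $\kappa$-equidistributed sequence $t_1,t_2,\dots$ in that ball. For small $r>0$ put
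$$S_r\nu=\int(\varphi_{rt})_\#\nu\ \kappa(t)\,dt .$$
This operator has a smooth kernel, so it takes weakly convergent sequences to smoothly convergent ones. It preserves the closedness and the class of $T_\nu$. For smooth $\nu$, $S_r\nu\to\nu$ smoothly as $r\to0$.

Throughout, $\chi$ is a cutoff equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$.

## 3. Closed Lagrangians with small phase

An *$\varepsilon$-Lagrangian* is an immersed compact oriented $n$-manifold with tangent planes in $\mathcal G_\varepsilon$. It may be disconnected. If it has boundary, we assume that it extends slightly past the boundary. Fix $\mu$ and $\gamma$ as in Theorem B.

**Proposition 1.** *For every $\varepsilon>0$ and $l\in\mathbb N$ there are a closed Lagrangian $L_0$ of class $k_0\gamma$, a number $r>0$, and a symplectomorphism $\varphi$ such that the following hold for $\mu'=\varphi_\#S_r|L_0|/k_0$ and $T'=T_{\mu'}$.*

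1. *For $|t|\le1$, the map $\varphi\varphi_{rt}$ is $\varepsilon$-close to the identity in $C^1$, and $\varphi\varphi_{rt}L_0$ is an $\varepsilon$-Lagrangian.*
2. *$\|\varpi_*\mu'-\mu\|_{C^0}+\|T'-T_\mu\|_{C^l}<\varepsilon$.*
3. *$T'(\psi\operatorname{Im}\Omega)=0$ for all $\psi\in C^\infty(X)$.*

A *pair* $(P,Q)$ consists of two $\varepsilon$-Lagrangians and an orientation-preserving identification of their boundary collars that commutes with the immersions. Then $P-Q$ is a cycle.

### 3.1 Constructing pairs

**Lemma 2.** *For every $\varepsilon$, some positive multiple of $\gamma$ is the class of a pair of $\varepsilon$-Lagrangians.*

*Proof.* Write $[\omega]=\sum_{i=1}^b a_i\omega_i$, with $\omega_i$ integral and $a_i$ independent over $\mathbb Q$. Then $\gamma\cap\omega_i=0$. Let $Y$ be the homotopy fibre product of
$$X\xrightarrow{(TX,\ \omega_i)}B\mathrm{SU}\times K(\mathbb Z^b,2)\xleftarrow{(\otimes\mathbb C,\ 0)}B\mathrm{SO}.$$
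A rational model of $Y$ is obtained from one of $X$ by adjoining exterior generators whose differentials are the $\omega_i$ and $c_3,c_5,\dots$. Since $X$ is formal [DGMS], the kernel of $H^*(X;\mathbb Q)\to H^*(Y;\mathbb Q)$ is the ideal generated by these classes. So $\gamma$ lifts to $Y$.

By the Pontryagin–Thom construction and Serre's finiteness theorem, a multiple of $\gamma$ is therefore represented by a map $g:M\to X$, with $M$ closed and oriented, such that $g^*[\omega]=0$ and $TM\otimes\mathbb C\cong g^*TX$ as stable $\mathrm{SU}$-bundles. As $\dim M=n$, they are isomorphic as $\mathrm{SU}(n)$-bundles. Treat each component of $M$ separately. Perturb $g$ to an immersion, and let $U\to X$ be an immersed tubular neighbourhood. Since $\omega$ is exact on $U$, the product $U\times\mathbb R$ is a contact manifold.

Consider Legendrian immersions into $U\times\mathbb R$ whose projections have tangent planes in $\mathcal G_\varepsilon$. This relation is locally integrable and microflexible, because the Legendrian relation is and the extra condition is open. After forgetting orientations, which are recovered by continuity, it is diffeomorphism invariant. Gromov's theorem ([Gr, §2.2.2], [EM, Ch. 13–14]) says that on an open manifold the inclusion of solutions of such a relation into formal solutions is a weak homotopy equivalence.

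The bundle isomorphism gives a formal solution on $M$. Deform it to a solution $f$ on $M\setminus\{p\}$, and to a solution $f'$ on a ball around $p$. On the punctured ball, $f$ and $f'$ are joined by a path of solutions homotopic to the evident formal path. Restrict this path to a shell $A=S^{n-1}\times[0,1]$, with $1$ the inner end. Subdivide it finely as $f=f_0,f_1,\dots,f_k=f'$.

Up to a small reparametrization, $f_i$ is the 1-jet graph of a small function over $f_{i-1}$. Cutting off the function and the reparametrization gives a solution $Q_i$ on $A$, equal to $f_{i-1}$ near the end $1$ and to $f_i$ near the end $0$. Let $Q=\bigsqcup Q_i$. Let $P$ consist of $f$ on $A$ and its exterior, the shells $f_1,\dots,f_{k-1}$, and $f'$ on $A$ and its interior.

The projections to $X$ form a pair. Concatenating the pieces gives a map $M\to U$ homotopic to the zero section, so the class is $g_*[M]$. ∎

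Let $\mathcal V$ be the real span of the measures $|P|-|Q|$, over all pairs of $\varepsilon$-Lagrangians of class zero.

**Lemma 3.** *If $\nu$ is compactly supported in $\mathcal G_\varepsilon$ and $T_\nu$ is exact, then $S_r\nu$ lies in the $C^\infty$-closure of $S_r\mathcal V$.*

*Proof.* The adjoint of $S_r$ takes distributions to smooth functions. By Hahn–Banach, it suffices to show that a smooth function $\Phi$ annihilating $\mathcal V$ is given on $\mathcal G_\varepsilon$ by a closed $n$-form.

The first step is the classification of null Lagrangians (compare [BCO]). In a Darboux chart, the integral of $\Phi$ over the graph of $df$ has the form $\int W(x,\nabla f,\nabla^2f)\,dx$. It is unchanged by small compactly supported variations of $f$. The fourth-order terms of the Euler–Lagrange equation give $D^2W(a\otimes a,a\otimes a)=0$ for all $a\in\mathbb R^n$, where $D$ differentiates in the Hessian variable $A$.

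Differentiating this identity in $a$ and in $A$ shows that $D^kW(a_1\otimes a_1,\dots,a_k\otimes a_k)$ is invariant under $a_i\mapsto a_i+sa_j$ for $i\ne j$. By the first fundamental theorem for $\mathrm{SL}_k$, it is a quadratic form $\sum c_{IJ}p_Ip_J$ in the Plücker coordinates of $a_1\wedge\dots\wedge a_k$. In particular it vanishes for $k>n$. The $k$-th derivative of the minor $\det A_{IJ}$ gives $p_Ip_J$, and the matrices $a\otimes a$ span the symmetric matrices. So $W$ is locally a linear combination of minors of $A$.

Thus, locally on each fibre, $\Phi$ is given by an $n$-covector. By (L1) and the connectedness of the fibres of $\mathcal G_\varepsilon$, it is given by a unique smooth primitive form $\beta$ on $X$.

Write $d\beta=\omega\wedge\eta$. The first variation of $\int\beta$ on a Lagrangian disc, under a Hamiltonian $F$ vanishing near its boundary, is $\pm\int F\,d\eta$. So $d\eta$ vanishes on $\mathcal G_\varepsilon$. It is also primitive, because $\omega\wedge d\eta=0$. Hence $d\eta=0$. Since $[\omega]\cup[\eta]=0$, hard Lefschetz gives $\eta=d\zeta$. Then $\beta-\omega\wedge\zeta$ is the required closed form. ∎

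### 3.2 Absorbing the negative part

We say that $P$ *contains a copy* of an immersed oriented manifold $U$ if the immersion of $U$ factors through an orientation-preserving embedding into the interior of $P$.

**Lemma 4.** *Let $K$ be a compact subset of an immersed Lagrangian $W$, covered by open sets $U_1,\dots,U_k$. Suppose that an $\varepsilon$-Lagrangian $P$ contains disjoint copies of the $U_i$. Then $P$ can be modified inside these copies to an $\varepsilon$-Lagrangian containing a copy of a neighbourhood of $K$. The modification changes the current by a boundary and changes $|P|$ arbitrarily little in the weak topology.*

*Proof.* Write $K$ as a union of compact sets $K_i\subset U_i$. By induction it suffices to treat $k=2$.

Choose a function $h$ on $W$, with regular value $0$, such that $K\cap\{h\le0\}\subset U_1$ and $K\cap\{h\ge0\}\subset U_2$. Choose a compact smooth domain $\Delta$ in $\{h=0\}\cap U_1\cap U_2$ whose interior contains $K\cap\{h=0\}$. Cut $P$ along both copies of $\Delta$ and reglue crosswise. The result contains a copy of a neighbourhood of $K$ whose closure avoids $\partial\Delta$.

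The result is immersed except along $\partial\Delta$. The normal bundle of $\partial\Delta$ in $W$ is trivial. In orthonormal normal coordinates $(y,w)\in\partial\Delta\times\mathbb C$, the singularity is the double cover $w=z^2$. In a Weinstein neighbourhood of $W$ with fibres orthogonal to $W$, replace this cover by the closure of the graph of
$$d\big(s\,\chi(|w|/s_0)\operatorname{Re}w^{3/2}\big),\qquad 0<s\ll s_0\ll1.$$
Near $w=0$ this is the smooth Lagrangian immersion $(y,z)\mapsto(y,z^2;\ \frac32s\operatorname{Re}(z\,dw))$.

Where $\chi=1$, it is the product of $\partial\Delta$ with a surface of phase $0$ in flat $T^*\mathbb C$, because $\operatorname{Re}w^{3/2}$ is harmonic. So its phase is arbitrarily close to that of $W$. Elsewhere it is $C^1$-close to $W$. The volume of the altered region is arbitrarily small. ∎

**Lemma 5.** *Let $(P,Q)$ be a pair such that $\varphi_{rt}P$ and $\varphi_{rt}Q$ are $\varepsilon$-Lagrangians for $|t|\le1$. Suppose that $\nu=S_r(|P|-|Q|)$ has positive density on a compact set $K$ containing the tangent planes of all $\varphi_{rt}Q$. Then $\nu$ is a weak limit of measures $|L|/k$, where $L$ is a closed $2\varepsilon$-Lagrangian of class $k[P-Q]$.*

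*Proof. Step 1: cancellation.* Let $(P',Q'\sqcup Q'')$ be a pair and let $s$ be small. Suppose that
$$S_s|P'|>C_0S_s|Q'|\tag{1}$$
on the tangent planes of all $\varphi_{st}Q'$, where $C_0$ is a large dimensional constant. For large $N$, we show how to remove the copies of $Q'$ from $\bigsqcup_{j\le N}\varphi_{st_j}(P',Q'\sqcup Q'')$. The class will be preserved. The phase bound, and the signed measure divided by $N$, will change arbitrarily little.

Mark a maximal $\delta$-separated set in $Q'$. Mark a maximal $20\delta$-separated set among the points of $P'$ at distance at least $10\delta$ from the boundary. As $\delta\to0$, every limit of $\delta^n$ times either counting measure is comparable to volume, with dimensional constants. By (1), for small $\delta$ the $\kappa$-averaged density in $\mathcal G$ of the moved $P'$-marks exceeds that of the moved $Q'$-marks, on a neighbourhood of the planes in question.

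Cover these planes by finitely many disjoint cells in that neighbourhood, each with diameter less than $\delta^2$, positive volume and null boundary. For large $N$, each cell contains more $P'$-marks than $Q'$-marks. Match each $Q'$-mark to its own $P'$-mark in the same cell.

Over the $5\delta$-disc at a matched $P'$-mark, the corresponding sheet of (the extension of) $Q'$ is the graph of $df$, where $|\nabla^if|=O(\delta^{3-i})$ for $i\le2$. Replace the disc by the graph of the differential of a cutoff of $f$, equal to $f$ on the $3\delta$-disc. Tangent planes move by $O(\delta)$. The positive part now contains disjoint copies of the sets in an open cover of $\bigsqcup\varphi_{st_j}Q'$.

By Lemma 4, we can make it contain a copy of this whole manifold. Delete the interior of that copy. Glue the new boundary to the corresponding old boundary of the positive part. The gluing is smooth because the collars agree.

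*Step 2: iteration.* Put $\nu_-=S_r|Q|$, and choose $k$ with $k\nu>C_0\nu_-$ on $K$. Consider the following assertion.

$(A_i)$ For every $\varepsilon'>\varepsilon$ and every neighbourhood $K'$ of $K$, there are integers $N$ and pairs $(P',Q_1\sqcup\dots\sqcup Q_i)$ of $\varepsilon'$-Lagrangians of class $Nk[P-Q]$ such that the $Q_j$ have tangent planes in $K'$, while $|P'|/N$ and each $|Q_j|/N$ are arbitrarily close to $k\nu+i\nu_-$ and $\nu_-$ respectively.

Taking $k$ copies of $\bigsqcup_{j\le N}\varphi_{rt_j}(P,Q)$ proves $(A_k)$. Given $(A_i)$ with $i\ge1$, choose first $s$ small and then a sufficiently accurate pair. Inequality (1) then holds near $K$ with $Q'=Q_i$, and Step 1 gives $(A_{i-1})$. The lemma is $(A_0)$. ∎

### 3.3 Proof of Proposition 1

Constant factors in $\varepsilon$ are harmless. For small $r_1$, the smooth measure $\mu_1=S_{r_1}\mu\ge0$ is supported in $\mathcal G_\varepsilon$ and is positive on $\overline{\mathcal G_{2\varepsilon_1}}$ for some $0<\varepsilon_1<\varepsilon$. Take $r$ so small that $\varphi_{rt}$ changes phases by less than $\varepsilon_1$. Put $K=\overline{\mathcal G_{2\varepsilon}}$.

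For $\xi\in K$, take a Darboux chart, unitary at the origin, in which $\varpi\xi=\mathbb R^n$. Let $D$ be a tiny disc of radius $s_0$ in $\mathbb R^n$. Let $D'$ be the graph over $D$ of $d\big(\frac12\chi(|x|/s_0)\tan(\theta(\xi)/n)|x|^2\big)$. Then $D$ is an $\varepsilon_1$-Lagrangian, $D'$ is a $C\varepsilon$-Lagrangian, and $S_r|D'|>0$ at $\xi$. By compactness, there are finitely many such pairs for which
$$S_r\Big(\mu_1+s\sum(|D'|-|D|)\Big)>0\quad\text{on }K$$
for all small rational $s>0$.

By Lemmas 2 and 3, after clearing denominators, this measure is a smooth limit of measures $S_r(|P|-|Q|)/k$. Here $[P-Q]=k\gamma$, $P$ is a $C\varepsilon$-Lagrangian, and $Q$ is an $\varepsilon$-Lagrangian. Lemma 5 applies to all good approximations. Letting $s\to0$ and $r\to0$, we find that $\mu_1$ is a weak limit of measures $|L_0|/k_0$, with $L_0$ a closed $C\varepsilon$-Lagrangian of class $k_0\gamma$. Hence we can choose $r$, and then $L_0$, so that $\mu_2=S_r|L_0|/k_0$ is arbitrarily $C^\infty$-close to $\mu_1$.

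It remains to arrange property 3. Let $\tau$ and $\tau_2$ be the closed $n$-forms representing $T_\mu$ and $T_{\mu_2}$. They are cohomologous, and are as close as we wish when $r_1$ is small. In a Weinstein neighbourhood of the diagonal of $X\times X$, the graph of a small $dF$ gives diffeomorphisms $\pi_1^F,\pi_2^F$ of $X$ such that $\varphi=\pi_2^F(\pi_1^F)^{-1}$ is symplectic. Property 3 becomes
$$(\pi_1^F)^*\tau_2\wedge(\pi_2^F)^*\operatorname{Im}\Omega=0 .$$

The left side has integral zero, and it vanishes at $(\tau_2,F)=(\tau,0)$. Its linearization in $F$ there, tested against $\psi$, is $\pm\int\langle dF|_\xi,d\psi|_\xi\rangle\,d\mu$. This operator is elliptic and invertible modulo constants. The implicit function theorem in Hölder spaces and elliptic regularity give a smooth solution $F$, small in any prescribed $C^k$ norm.

Properties 1 and 2 follow. For the estimate on $\varpi_*\mu'$, note that $\varpi\varphi\varphi_{r_1t}$ is a diffeomorphism of $\mathcal S$ that is $C^1$-close to the identity. ∎

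## 4. A network of necks

Apply Proposition 1 with a fixed large $l$, and put
$$\Sigma=\bigsqcup_{j\le N}\varphi\varphi_{rt_j}L_0 .$$
Multiply all lengths by a large factor $\lambda$, and set $\Theta=Nk_0\lambda^{-n}$. As $N\to\infty$, the measure $|\Sigma|/\Theta$ converges to the measure with the same density as $\mu'$ relative to the new volume. We keep the names $\mu'$ and $T'$.

**Conventions.** We choose small parameters $m,m_1,\sigma,\varepsilon,\lambda^{-1},N^{-1}$, in that order. Constants $C,c$ depend only on $X$ and $\mu$. An error $o(1)$ can be made as small as desired after $m,m_1,\sigma$ are fixed. We write $f^*$ for the supremum of $f$ over the unit ball around a point, and
$$I_j(\psi)=\int_X|\nabla^j\psi|^* .$$

On balls of any fixed radius, $X$ is $o(1)$-close to flat space in each $C^k$. Each intrinsic ball of $\Sigma$ of fixed radius is embedded and $o(1)$-close to an affine plane of phase $0$. Each unit ball of $X$ contains volume at most $C\Theta$ of $\Sigma$. Given $c_0>0$, the points of $\Sigma$ whose position and tangent plane are within $c_0$ of a given element of $\mathcal S$ have volume at least $c(c_0)\Theta$.

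### 4.1 Lawlor necks

A *Lawlor pair* is an ordered pair of planes that is $\mathrm{SU}(n)$-equivalent to
$$\Pi^+=\mathbb R^n,\qquad \Pi^-=-\operatorname{diag}(e^{i\phi_j})\mathbb R^n,\qquad \phi_j>0,\quad\textstyle\sum\phi_j=\pi,$$
where the minus sign reverses orientation. We only use angles in a fixed compact neighbourhood of $(\pi/n,\dots,\pi/n)$.

Let $\Gamma(r)$ be the decaying radial solution of $\Delta\Gamma=\delta_0$ on $\mathbb R^n$. For every Lawlor pair and every $s>0$, there is an embedded special Lagrangian $S^{n-1}\times\mathbb R\subset\mathbb C^n$ whose ends are the graphs over $\Pi^\pm$ of $df_\pm$, where
$$f_\pm=\pm s^n\Gamma+O(s^{n+2}r^{-n}),\tag{2}$$
with the corresponding bounds on derivatives. Changing $s$ dilates the neck. We call $s^n$ its *charge*.

These are Lawlor's necks ([La], [J, §6]). Expansion (2) is read off from their parametrization $\{(z_j(y)x_j)_j:y\in\mathbb R,\ |x|=1\}$, where $a_j>0$ and
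$$z_j(y)=\sqrt{a_j^{-1}+y^2}\,\exp\int_{-\infty}^y\frac{i\,a_j|t|\,dt}{(1+a_jt^2)\sqrt{\prod_k(1+a_kt^2)-1}}.$$

**Chains.** Let $\Pi\ni p$ and $\Pi'\ni p'$ be affine planes of phase $0$ with $|p-p'|\le C$. For a fixed $k$, there are affine planes $\Pi=\Pi_0,\dots,\Pi_k=\Pi'$ such that $(\Pi_{i-1},\Pi_i)$ is a Lawlor pair meeting at $p_i$, and
$$p_1=p,\qquad p_k=p',\qquad 10\le|p_{i+1}-p_i|\le C'.$$

To see this, note that the allowed successors of a linear plane $\Pi$ contain a ball of fixed radius around $-e^{i\pi/n}\Pi$. The map $\Pi\mapsto-e^{i\pi/n}\Pi$ is an isometry of the compact connected space $\mathrm{SU}(n)/\mathrm{SO}(n)$. So the directions can be chosen for a fixed odd $k\ge5$.

Group $\Pi_1,\dots,\Pi_{k-1}$ into consecutive pairs, each of which is uniformly transverse. Write $p'-p$ as a sum of bounded vectors, one for each pair, at distance at least $10$ from both linear planes of that pair. This is possible because there are at least two pairs. The components of these vectors along the planes are the increments $p_{i+1}-p_i$.

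### 4.2 The network

Choose a maximal $R$-separated set in $L_0$, where $R$ is a large constant. Its images in $\Sigma$ are called *hubs*. Choose a maximal $1$-separated set $\{z\}$ in $X$, and write $z\sim z'$ if $d(z,z')\le3$. Let $V_z$ be the set of hubs whose nearest point of this set is $z$, breaking ties arbitrarily. The counting argument of Lemma 5, as $\lambda\to\infty$ and then $N\to\infty$, gives
$$c\Theta R^{-n}\le\#V_z\le C\Theta R^{-n},$$
with constants independent of $R$.

For each $z\sim z'$, including $z=z'$, put an expander graph on $V_z\cup V_{z'}$, with bounded degree and edge expansion at least $c$ [HLW]. By max-flow min-cut, a function on its vertices with sum zero and supremum norm at most $1$ is the divergence of an edge flow bounded by $C$.

For each edge $vv'$, design one chain from the sheet of $v$ to the sheet of $v'$, and one in the opposite direction. At each hub, take the endpoints of its chains to be $10$-separated and within distance $C$ of the hub.

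We now realize the intermediate planes by sheets of $\Sigma$, one at a time. For $\Pi_i$, choose a point of $\Sigma$ whose position and tangent plane are within a small constant $c_0$ of $(p_i,\Pi_i)$. Require it to have intrinsic distance at least $R_1$ from all hubs and all earlier choices. Here $R_1$ is much larger than the size of a chain, and is independent of $R$.

The available volume is at least $c\Theta$, and the forbidden part of it is at most $C\Theta R^{-n}$. So all choices are possible once $R$ is large. Fix such an $R$. By transversality, consecutive sheets meet within distance $1$ of the designed points.

We obtain a set of double points $e$, each with an ordered pair of preimages $e^+,e^-\in\Sigma$. All these preimages are intrinsically $8$-separated. The tangent planes at $e^\pm$ are $o(1)$-close to a Lawlor pair.

For a signed measure $\nu$ on $\Sigma$, let $\|\nu\|_\flat$ be the least constant such that
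$$|\nu(f)|\le\|\nu\|_\flat\int_\Sigma|\nabla f|^*\qquad\text{for all }f\in C^\infty(\Sigma),$$
where intrinsic balls are used. This norm is at most $C$ for a sum of measures that have total mass zero, bounded variation, and supports of bounded intrinsic diameter and bounded overlap. Each hub and each intermediate sheet carries equally many points $e^+$ and $e^-$. Hence
$$\Big\|\sum_e(\delta_{e^+}-\delta_{e^-})\Big\|_\flat\le C.\tag{3}$$

**Lemma 6.** *Suppose that $h$ is a function on $\Sigma$ with $|h|\le1$ and*
$$\Theta^{-1}\Big|\int h\psi\Big|\le I_1(\psi)+I_2(\psi)\qquad\text{for all }\psi\in C^\infty(X).\tag{4}$$
*Then there are numbers $|q_e|\le C$ with $\|h-\sum q_e(\delta_{e^+}-\delta_{e^-})\|_\flat\le C$.*

*Proof.* Move the mass of $h$ to the intrinsically nearest hubs. This gives a measure $h'$ with bounded atoms and $\|h-h'\|_\flat\le C$. It satisfies (4) up to a constant. Put $Q_z=h'(V_z)$.

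Let $\psi_z$ be a partition of unity with bounded derivatives, subordinate to the balls $B(z,\frac32)$. Testing with $\sum c_z\psi_z$ gives
$$\Big|\sum c_zQ_z\Big|\le C\Theta\sum_{z\sim z'}|c_z-c_{z'}|$$
for all real $c_z$. By duality, $(Q_z)$ is the divergence of a flow $\Phi_{zz'}$ bounded by $C\Theta$. If $\pi_z$ is the uniform probability measure on $V_z$, then
$$h'=\sum_z\big(h'|_{V_z}-Q_z\pi_z\big)+\sum_{z\sim z'}\Phi_{zz'}(\pi_z-\pi_{z'}).$$

Each summand is a bounded function with sum zero on one expander. Hence $h'=\sum c_{vv'}(\delta_v-\delta_{v'})$, summed over edges, with $|c_{vv'}|\le C$. Put $q_e=c_{vv'}$ along the chain from $v$ to $v'$, and $q_e=0$ along the opposite chain. The remainder is a sum of bounded dipoles on single sheets, with bounded overlap. ∎

## 5. Gluing and local linear theory

At each $e$, choose a Darboux chart in which the two sheets are exactly a Lawlor pair and the Calabi–Yau structure is $o(1)$-close to the standard one. Such a chart is obtained by two successive symplectic shears. Insert the neck of charge $\sigma^n$, with $f_\pm$ replaced by $\chi(r)f_\pm$.

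The result is a closed connected immersed Lagrangian $L$ of class $Nk_0\gamma$. Outside the cores $r\le C\sigma$ it is a graph over $\Sigma$, and we use this to identify functions on the two.

Put $\rho=\min\{1,(\sigma^2+|z|^2)^{1/2}\}$ on the necks, where $z$ is the chart coordinate, and $\rho=1$ elsewhere. Then $L$ has bounded geometry at scale $\rho$. Let $|f|_k(x)$ be the scale-invariant $C^{k,1/2}$ norm on the ball of radius $c\rho(x)$. Define
$$w=1+\sigma^2\rho^{-n-2},\qquad\|f\|=\sup_L|f|_0/w .$$
The integrals of $w$ and of $\rho^{1-n}$ over the part of $L$ in a unit ball of $X$ are at most $C\Theta$.

The function $B=\delta_0-\Delta(\chi\Gamma)$ on $\mathbb R^n$ is smooth, is supported in $\frac12\le r\le1$, and has integral $1$. Let $B_e$ be its copy at $e^+$ minus its copy at $e^-$, each normalized to have integral $1$ on $\Sigma$. We record three consequences of (2). Errors $O(\cdot)$ are measured in $\|\cdot\|$.

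**(a)** The phase of $L$ satisfies $|\theta|_k\le C_k\sigma^n$, and
$$\sin\theta=-\sigma^n\sum_e B_e+O(\sigma^{n+1}).$$

**(b)** Let $\alpha_e$ be minus the closed 1-form describing the variation of the cut-off neck with its charge. It is supported in the neck, and on the ends it equals $\mp d(\chi(\Gamma+O(\sigma^2r^{-n})))$. On the exact neck it is harmonic, since it comes from a family of special Lagrangians. Thus
$$|\alpha_e|_1\le C\rho^{1-n},\qquad\operatorname{div}\alpha_e=B_e+O(\sigma).$$

**(c)** For a function $f$ on $\Sigma$, let $\hat f=(1-\chi(r/C\sigma))f$ on $L$. The graph metric differs from that of $\Sigma$ by $O((\sigma/\rho)^{2n})+o(1)$, and $(\sigma/\rho)^{2n}\rho^{-2}\le\sigma w$. Hence
$$|\hat f|_2\le C\|f\|_{C^{2,1/2}},\qquad\|\Delta_L\hat f-\widehat{\Delta_\Sigma f}\|\le C\sigma\|f\|_{C^{2,1/2}}.$$

**Lemma 7.** *If $\|h\|_{C^{0,1/2}(\Sigma)}+\|h\|_\flat\le1$, there is a function $f$ on $\Sigma$ with*
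$$\|f\|_{C^{2,1/2}}\le C/m,\qquad\|\Delta f-h\|_{C^{0,1/2}}\le Cm.$$
*The same holds with $m_1$ in place of $m$.*

*Proof.* Put $f(x)=\int_\Sigma\chi(md)\Gamma(d)h(y)\,dy$, where $d=d_\Sigma(x,y)$. The part $\chi(d)\Gamma(d)$ of the kernel contributes at most $C$. The rest contributes at most $C/m$, by the bound on $\|h\|_\flat$.

Since $\Sigma$ is $o(1)$-flat at scale $1/m$,
$$\Delta f-h=-\int m^nB(md)h(y)\,dy+o(1)\quad\text{in }C^{0,1/2}.$$
The bound on $\|h\|_\flat$ makes this integral $O(m)$ in $C^1$. Interior Schauder estimates finish the proof. ∎

For $\psi\in C^\infty(X)$, put $\eta_\psi=\iota_{\nabla\psi}\operatorname{Re}\Omega$. Since $\Omega$ is parallel, $|d\eta_\psi|\le C|\nabla^2\psi|$. On a Lagrangian of phase $\theta$, the form $\eta_\psi$ restricts to $*d\psi+O(|\theta||\nabla\psi|)$. For a closed 1-form $b$ on $L$, define
$$U(b)(\psi)=-\Theta^{-1}\int_Lb\wedge\eta_\psi .$$

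**Lemma 8.** *Suppose that a function $E$ on $L$ satisfies $\|E\|\le1$ and (4). Then there is a closed 1-form $b$ with*
$$|b|_1\le Cm^{-1}\rho^{1-n},\qquad\|\operatorname{div}b-E\|\le Cm,\qquad|U(b)(\psi)|\le Cm^{-1}I_2(\psi).$$

*Proof.* On any minimal $n$-dimensional submanifold of $\mathbb C^n$,
$$\Delta(s^2+|z|^2)^{1-n/2}\le-n(n-2)s^2(s^2+|z|^2)^{-1-n/2}.$$
Extend the metric of $L$ on $r\le\frac12$ to a compactly supported $o(1)$ perturbation of the complete Lawlor neck. The displayed functions with $s=\sigma$ and $s=1$ remain barriers. By exhaustion, the maximum principle and Schauder estimates, we can solve $\Delta v_e=\chi(2r)E$ with $|v_e|_2\le C\rho^{2-n}$ on $r\le1$.

Put $f_1=\sum\chi(r)v_e$. Then $E-\Delta_Lf_1$ vanishes on $r\le\frac14$ and is bounded in $C^{0,1/2}$. Integration by parts shows that it satisfies (4) up to a constant. Push it forward as a measure to get a function $h$ on $\Sigma$. This changes the function by $O(\sigma)$ and preserves (4) up to a constant.

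By Lemma 6, there are $|q_e|\le C$ with $\|h-\sum q_eB_e\|_\flat\le C$. Apply Lemma 7 to this difference to get $f_2$, and set
$$b=df_1+\sum q_e\alpha_e+d\hat f_2.$$
The first two estimates follow from (b) and (c).

For the exact terms, the third estimate follows from Stokes' theorem. On the chart at $e$, the Poincaré lemma writes $\eta_\psi$ as an exact form plus a form bounded by $C\sup|\nabla^2\psi|$. The exact form pairs to zero with the closed, compactly supported form $\alpha_e$. Summing over $e$ completes the proof. ∎

## 6. The nonlinear equation

The normal exponential map and Moser's argument give an immersed Weinstein neighbourhood of $L$ of width $c\rho$, with uniform scale-invariant bounds. For a closed 1-form $a$ in this neighbourhood, let $j_a:L\to X$ be its graph. Put
$$E(a)=\frac{j_a^*\operatorname{Im}\Omega}{\mathrm{vol}_L},\qquad u(a)(\psi)=\Theta^{-1}\int_Lj_a^*(\psi\operatorname{Im}\Omega).$$
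We must solve $E(a)=0$. Note that $u(a)(1)=0$, because $\int_\gamma\operatorname{Im}\Omega=0$.

The functional $u$ records the error at large scales. Let $\|u\|$ be the supremum of $|u(\psi)|$ over the set $\mathcal T$ of functions which satisfy, for some $x\in X$,
$$|\nabla^j\psi|\le(1+d(x,\cdot))^{1-2n-j},\qquad j=0,1,2.$$
For $s=m$ or $s=m_1$, splitting $\psi$ with the cutoff $\chi(s\,d(x,\cdot))$ shows that
$$|u|\le sA\,I_0\ \text{ and }\ |u|\le s^{-1}A\,I_2\quad\Longrightarrow\quad\|u\|\le CA.\tag{5}$$
We also always have
$$|u(a)|\le C\|E(a)\|\,I_0.\tag{6}$$

### 6.1 Nonlinear estimates

Contracting $\omega\wedge\operatorname{Im}\Omega=0$ with $J\nabla\psi$ gives $d(\psi\operatorname{Im}\Omega)=\omega\wedge\eta_\psi$. Consider a family of closed Lagrangians $j_t$ with velocity $v$ and variation form $b=-j_t^*\iota_v\omega$. Then
$$\frac d{dt}\int j_t^*(\psi\operatorname{Im}\Omega)=-\int b\wedge j_t^*\eta_\psi.\tag{7}$$

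Call $a$ *small* if $|a|_1\le m^2\sigma^2/\rho$. Suppose that $a$ and $a-b$ are small and that $|b|_1\le A_1+A_2\rho^{1-n}$. We claim that
$$\|E(a-b)-E(a)+\operatorname{div}b\|\le C(\sigma^{4/5}A_1+m^2A_2),\tag{8}$$
$$|u(a-b)-u(a)+U(b)|\le C\sigma(A_1+A_2)\,I_2.\tag{9}$$

The linearization of $E$ at $0$ is $b\mapsto\operatorname{div}(\cos\theta\,b)$. By (a) and scaling, the error in (8) has local norm at most $Cm^2\sigma^2\rho^{-3}|b|_1$. Now (8) follows from $\sigma^2\rho^{-n-2}\le w$ and $\sigma^{6/(n+2)}\rho^{-3}\le w$.

For (9), apply (7) to $j_{a-tb}$. By the homotopy formula, $j_{a-tb}^*\eta_\psi-j_0^*\eta_\psi$ is an exact form plus a form bounded by $C|a-tb|\,|\nabla^2\psi|^*$. The exact form pairs to zero with $b$, and $|a-tb|\le\sigma$.

### 6.2 The iteration step

**Lemma 9.** *Let $a$ be small, let $2\le\ell\le\sigma^{-1/2}$, and put $H=\ell\|E(a)\|+\|u(a)\|/\ell$. There is a closed 1-form $b$ with*
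$$|b|_1\le C\ell H+Cm^{-1}H\rho^{1-n}$$
*such that, if $a-b$ is small, then*
$$\|E(a-b)\|\le CmH,\qquad\|u(a-b)\|\le CH.$$

*Proof.* Write $E=E(a)$ and $u=u(a)$.

*The ambient correction.* Let $M$ be radial mollification at unit scale in normal coordinates. It preserves constants and satisfies $|\psi-M\psi|\le C|\nabla^j\psi|^*$ for $j=1,2$.

By Proposition 1, the form $\mathcal B(F,\psi)=T'(dF\wedge\eta_\psi)$ defines a uniformly elliptic divergence-form operator on $X$. Before rescaling, its coefficients are uniformly bounded in $C^l$. Its Green function therefore satisfies the standard scale-invariant estimates $|\nabla_x^k\nabla_y^jG|\le Cd^{\,2-2n-k-j}$. Since $u(1)=0$, we can solve
$$\mathcal B(F,\psi)=-u(M\psi)\qquad\text{for all }\psi.$$
For $k=1,2,3$, each component of $\nabla^kF(x)$ equals $u(\psi_k)$, where $\psi_k$ is a component of $-\nabla_x^kMG(x,\cdot)$. The Green estimates and interior regularity give
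$$|\nabla^j\psi_k|\le C(1+d(x,\cdot))^{2-2n-k-j},\qquad j\le2.$$

Thus $|\nabla F|\le C\|u\|\le C\ell H$. For $k=2,3$, split $\psi_k$ at radius $\ell$. The inner part has $I_0\le C\ell$, and the outer part lies in $(C/\ell)\mathcal T$. By (6),
$$|\nabla^2F|+|\nabla^3F|\le CH.$$
In particular $|dF|_1\le C\ell H$ on $L$. By (a), the mean curvature of $L$ is $O(\sigma^n/\rho)$. Hence $\|\Delta_LF\|\le CH$.

Next we show that
$$|U(dF)(\psi)-u(M\psi)|\le CH\,I_2(\psi).\tag{10}$$
Shrinking the charges to zero sweeps out a chain between $L$ and $\Sigma$. By (b), it has mass at most $C\sigma^n$ per neck. By Stokes' theorem, replacing $L$ by $\Sigma$ in $U(dF)$ costs at most $C\sigma^n\ell H\,I_2$.

For fixed $\lambda$, the forms $dF\wedge\eta_\psi$ with $\|\nabla F\|_{C^1}\le1$ and $I_2(\psi)\le1$ are precompact in $C^0$. So, for large $N$, replacing $\Sigma/\Theta$ by $T'$ costs $o(1)\ell H\,I_2$. This proves (10).

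*The local correction.* We have
$$\Big|\Theta^{-1}\!\int_LE\psi-u(M\psi)\Big|\le C\|E\|\,I_1,\qquad\Big|\Theta^{-1}\!\int_L\psi\Delta_LF-U(dF)(\psi)\Big|\le C\sigma^n\ell H\,I_1.$$
The first inequality holds because $j_a$ moves points by less than $1$. The second follows from integration by parts and (a). Together with (10), they show that $(E-\Delta_LF)/(CH)$ satisfies the hypotheses of Lemma 8. Let $b'$ be the resulting form multiplied by $CH$, and put $b=dF+b'$.

Lemma 8 and (8) give
$$\|E(a-b)\|\le C(m+\sigma^{4/5}\ell)H\le CmH.$$
By (6), $|u(\psi-M\psi)|\le CH\,I_2$. Combining this with (9), (10) and Lemma 8 gives $|u(a-b)|\le Cm^{-1}H\,I_2$. Finally, (5) and (6) give $\|u(a-b)\|\le CH$. ∎

### 6.3 Starting and summing the iteration

By (3), Lemma 7 with parameter $m_1$ applies to a fixed multiple of $\sum B_e$. It gives $f_0$ with $\|f_0\|_{C^{2,1/2}}\le C/m_1$ and $\Delta f_0=\sum B_e+O(m_1)$. Put $a_0=\sigma^nd\hat f_0$. Then $|a_0|_1\le C\sigma^n/(m_1\rho)$.

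The quadratic error in $E(a_0)$ is at most $Cm_1^{-2}\sigma^{2n}\rho^{-4}\le Cm_1^{-2}\sigma^{n+1}w$. So (a) and (c) give
$$\|E(a_0)\|\le Cm_1\sigma^n.$$

The functional $\psi\mapsto\Theta^{-1}\int_\Sigma\psi\operatorname{Im}\Omega$ kills constants. By property 3 of Proposition 1 and the compactness argument used for (10), it is bounded by $o(1)I_2$. Now increase the charges from $0$ to $\sigma^n$. Formula (7) and the estimate for $\alpha_e$ in the proof of Lemma 8 give $|u(0)|\le C\sigma^nI_2$. By (9) and Stokes' theorem, $|u(a_0)|\le Cm_1^{-1}\sigma^nI_2$. Hence (5) and (6) give
$$\|u(a_0)\|\le C\sigma^n.$$

Apply Lemma 9 once with $\ell=m_1^{-1/2}$, so that $H\le Cm_1^{1/2}\sigma^n$. Then apply it repeatedly with $\ell=m^{-1/2}$. Each step replaces $H$ by at most $2Cm^{1/2}H$. Fix $m$ so that this factor is at most $\frac12$. By induction, all iterates satisfy
$$|a|_1\le\frac{C\sigma^n}{m_1\rho}+C(m)\,m_1^{1/2}\sigma^n\rho^{1-n}.\tag{11}$$
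Since $n\ge3$ and $\rho\ge\sigma$, the right side is less than $m^2\sigma^2/\rho$ once first $m_1$ and then $\sigma$ are small. So every iterate is small, and the induction continues.

The iterates converge in $C^{1,1/2}$ to a closed form $a$ with $E(a)=0$. By elliptic regularity, $j_a$ is a smooth special Lagrangian immersion of phase $0$.

Outside a fraction of the volume that tends to zero with $\sigma$, its tangent planes approach those of $\Sigma$. Therefore, in the original metric, $|j_aL|/(Nk_0)$ is as close to $\mu$ as we wish. This proves Theorem B apart from the statements about self-intersections.

## 7. Self-intersections

Constants may now depend on $m$ and $m_1$. At the solution $a$, the kernel of $DE(a)$ on closed forms consists of the harmonic 1-forms of the induced metric. We claim:

> If $x_1,\dots,x_k$ are distinct points with the same image under $j_a$, and $k\le3$, then the harmonic 1-forms surject onto $\bigoplus T_{x_i}^*L$.

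Estimates (8) and (9) also hold for the differentials of $E$ and $u$. Since $E(a)=0$, the functional $Du(a)b$ is $\Theta^{-1}$ times the push-forward of $DE(a)b$ under $j_a$. So the proof of Lemma 9 and its iteration apply to the linearized equation. They show that any closed form $b^0$ differs from a harmonic form by at most
$$C\big(\|DE(a)b^0\|+\|Du(a)b^0\|\big)\rho^{1-n}.\tag{12}$$

Fix a unit covector at $x_1$. If $x_1$ lies in the region $r\le\frac12$ of a neck $e$, realize the covector by a linear function on the chart, and restrict that function to the two sheets at $e^\pm$. Otherwise realize it by a linear function on the one sheet through $x_1$. In normal coordinates on these sheets, take the linear functions with the same differentials and cut them off at radius $\sigma^{-n}$. We obtain a function $f$ on $\Sigma$ with $|\nabla f|\le C$ and $\|\nabla^2f\|_{C^1}\le C\sigma^n$.

At each neck $e'$, let $f_{e'}$ be the linear function on $\mathbb C^n=\Pi^+\oplus\Pi^-$ determined by $df(e'^\pm)$. Set $b^0=d(f_{e'}\circ j_a)$ on $r\le\frac12$, and $b^0=df$ outside the necks. On the remaining annuli, use $\chi$ to interpolate between the potentials $f(e'^\pm)+f_{e'}\circ j_a$ and $f$. By (11) and interior regularity, these potentials differ by $O(\sigma^n)$ in $C^{2,1/2}$.

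Since $j_a$ is minimal, linear functions in the charts are harmonic up to $o(1)$. Hence $\|DE(a)b^0\|\le C\sigma^n$. The support of $b^0$ has volume bounded independently of $N$, so $\|Du(a)b^0\|=o(1)$. By (12), $b^0$ is within $C\sigma$ of a harmonic form in the supremum norm.

At $x_1$, the form $b^0$ equals the chosen covector up to $O(\sigma)$. It vanishes at the other $x_i$. Indeed, the balls supporting $f$ are embedded and nearly flat, and the necks on them are $8$-separated. So a point of $\operatorname{supp}b^0$ with the same image as $x_1$ lies, together with $x_1$, in one small disc or in one neck region $r\le2$. The map $j_a$ is injective on these sets. Repeating the construction at each $x_i$ proves the claim for small $\sigma$.

By McLean's theorem [McL], the special Lagrangian immersions near $j_a$ form a smooth family whose tangent space is the space of harmonic 1-forms. By the claim and compactness, the evaluation maps of this family at two and at three distinct points are transverse to the diagonals of $X^2$ and $X^3$. By Sard's theorem, a generic member has only transverse double points.

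Finally, let $n=3$. Y.-I. Lee [YL] proved that a closed connected immersed special Lagrangian in a compact Calabi–Yau threefold, with only transverse double points, is a limit of embedded special Lagrangians for the same Calabi–Yau structure (see also [J, §9]). These are obtained by inserting shrinking Lawlor necks, so they have the same class and their measures converge. This completes the proof of Theorem B, and hence of Theorem A. ∎
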